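\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title{Bifurcation at a semisimple resonance and\\ the existence of time-periodic vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

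\begin{document}
\maketitle

\begin{abstract}
We prove that the vacuum Einstein equations admit \emph{geons}: smooth, geodesically complete solutions without horizons which are periodic in time and not stationary. For a negative cosmological constant they bifurcate from anti-de Sitter space in every spacetime dimension $n+1\geq5$ and have the same conformal infinity. More generally, for each $q\leq n/4$ we unfold a $q$-fold semisimple resonance into a $q$-parameter family of solutions which oscillate with $q$ frequencies.

For a vanishing cosmological constant we construct geons on $\R^{1+3}\times\T^3$ which are asymptotic to, and arbitrarily close to, the flat Kaluza--Klein metric. They consist of two resonant gravitational waves which travel in opposite directions around a compact dimension and are confined by their mutual attraction.
\end{abstract}

\section{Introduction}

\subsection{Geons}

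A normal mode of a linear conservative system is a periodic orbit. By the Lyapunov centre theorem it survives a nonlinear perturbation if its frequency is simple and its other harmonics avoid the spectrum. In this article we study the corresponding question for the vacuum Einstein equations: can a gravitational wave form a regular, spatially confined object which oscillates for ever?

Such objects were proposed by Wheeler \cite{Wheeler} and by Brill \& Hartle \cite{BH}, and are called \emph{geons}. They are not expected in the asymptotically flat setting, where a time-periodic vacuum solution is stationary near infinity (Alexakis \& Schlue \cite{AS}). A negative cosmological constant supplies confinement, but anti-de Sitter space violates the nonresonance condition completely, because all its normal frequencies are integers. These resonances drive the instability observed by Bizo\'n \& Rostworowski \cite{BR}; an instability theorem for the Einstein--massless Vlasov system was proved by Moschidis \cite{Mos}. Dias, Horowitz \& Santos \cite{DHS} nevertheless found formal expansions for vacuum geons. They were computed numerically by Horowitz \& Santos \cite{HS} in four dimensions and by Ishii \& Murata \cite{IM} in five; see also Maliborski \& Rostworowski \cite{MR} for a scalar-field model. Geons with Kaluza--Klein asymptotics were computed in six dimensions by Dias \emph{et al.} \cite{DIMSW}.

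To our knowledge there is no existence proof in any of these cases. The closest theorems concern stationary metrics with a deformed conformal infinity (Anderson, Chru\'sciel \& Delay \cite{ACD}), boson stars, in which a matter field oscillates in a stationary metric (Bizo\'n \& Wasserman \cite{BW}; Chru\'sciel, Delay \& Klinger \cite{CDK}), and model equations on a fixed background (Chatzikaleas \& Smulevici \cite{CS}).

Our strategy comes from the resonant Lyapunov centre theorem of Ahmad, Groves \& Nilsson \cite{AGN} for hydroelastic waves. They retain all modes of a semisimple resonance in a Lyapunov--Schmidt reduction and solve separately for the mean mode. Reversibility and phase invariance allow them to cancel an amplitude from each reduced equation, and the remaining equations are solved for detuning parameters. We combine this scheme with a symmetry under which a metric has \emph{no higher harmonics in time}, so that the Einstein equations become elliptic. In five dimensions this symmetry is that of Ishii \& Murata \cite{IM}, a rotating version of the ansatz of Bizo\'n, Chmaj \& Schmidt \cite{BCS}.

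\subsection{The main result}

Anti-de Sitter space is $\R\times\R^n$ with the metric
$$g_0=-V^2\dd t^2+g_H,\qquad V=\sqrt{1+|x|^2},\qquad g_H=|\dd x|^2-\dd V^2.$$
It solves
\begin{equation}\label{Einstein}
\Ric(g)=-ng,
\end{equation}
and the slice $\Sigma=\{t=0\}$ is hyperbolic space. We measure a spacetime tensor field along $\Sigma$ by splitting it with respect to $V\dd t$ and $T^*\Sigma$ and using $g_H$. Let $\CC^k$ be the space of such fields for which
$$\|h\|_k=\|V^{n-1}h\|_{C^{k,1/2}(\Sigma,g_H)}$$
is finite. For $1\leq q\leq n/4$ write $x=(\zeta_1,\ldots,\zeta_q,x')\in(\C^2)^q\times\R^{n-4q}$ and
$$\zeta_j=(u_j,v_j),\qquad r_j=|\zeta_j|,\qquad\theta_j=u_j\,\dd v_j-v_j\,\dd u_j.$$

\begin{theorem}\label{main}
Suppose that $n\geq4$ and $1\leq q\leq n/4$. There exist $\eps>0$ and a family of smooth Lorentzian solutions
\begin{equation}\label{form}
g_s=g_0+h_0+\sum_{j=1}^q\psi_j\re(\ee^{-\ii\omega_jt}\theta_j^2),\qquad s\in\R^q,\ |s|<\eps,
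\end{equation}
of \eqref{Einstein} on $\R\times\R^n$, in which $h_0$ and $\psi_j$ are independent of $t$, with the following properties.
\begin{itemize}
\item[(i)] The frequencies $\omega_j$ and the tensor $h=(g_s-g_0)|_\Sigma\in\CC^3$ are analytic in $s$, and
$$\omega_j=n+2+O(|s|^2),\qquad\Big\|h-\sum_{j=1}^qs_jV^{-n-2}\re\theta_j^2\Big\|_3=O(|s|^2).$$
\item[(ii)] The metric $V^{-2}g_s$ has a $C^2$ extension to conformal infinity, where it induces the standard metric of $\R\times S^{n-1}$. The metric $g_s$ is geodesically complete, and each point is joined to conformal infinity by future- and past-directed timelike curves.
\item[(iii)] For $s\neq0$ no Killing field of $g_s$ is timelike throughout a region $\{|x|>R\}$. In particular $g_s$ is not stationary.
\end{itemize}
\end{theorem}

Taking $q=1$ gives time-periodic geons in every dimension $n+1\geq5$. Theorem \ref{main} is proved in Section \ref{proof}.

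\begin{remark}
The case $n=3$ is not covered and remains open. For $q\geq2$ the solutions are quasiperiodic in time, but we do not compute the frequency shifts and so do not assert that the $\omega_j$ are rationally independent.
\end{remark}

\subsection{Kaluza--Klein geons}

Now let the cosmological constant vanish. Consider $\R\times\R^3\times S^1\times\T^2$ with coordinates $(t,x,z,y)$, where $S^1=\R/2\pi\mathbb Z$ and $\T^2$ is any flat torus, and denote its flat Lorentzian metric by $g_\flat$. The linear waves
$$\re\big(\ee^{\ii(\pm z-t)}(\dd y_1+\ii\,\dd y_2)^2\big)$$
are in $1:1$ resonance. As in \cite{AGN}, either mode alone depends upon a single phase, and it is their superposition which is of interest: to leading order parallel waves exert no force upon each other, while opposing waves attract. Their common frequency lies at the edge of the continuous spectrum, so that the reduced equation is a partial differential equation, namely the Choquard equation
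\begin{equation}\label{Choquard}
-\Delta Q+Q=\Psi Q,\qquad\Psi=(-\Delta)^{-1}Q^2\qquad\text{in }\R^3.
\end{equation}
Let $Q$ be its positive radial ground state.

\begin{theorem}\label{KK}
For each sufficiently small $\eps>0$ there is a smooth, Ricci-flat Lorentzian metric
\begin{equation}\label{KKform}
g=-N^2\dd t^2+\gamma+\cosh\eta\,|\dd y|^2+\sinh\eta\,\re\big(\ee^{-\ii\omega t}(\dd y_1+\ii\,\dd y_2)^2\big),\qquad\omega=\sqrt{1-\eps^2},
\end{equation}
where $N$, $\eta$ are functions and $\gamma$ is a Riemannian metric on $\R^3\times S^1$, such that
\begin{itemize}
\item[(i)] $\eta=\eps^2Q(\eps x)\cos z+O(\eps^3)$ and $|g-g_\flat|\lesssim\eps^2(1+\eps|x|)^{-1}$, while the first derivatives of $g$ have $L^2$ norm $O(\eps^{1/2})$ on each slice of constant $t$;
\item[(ii)] $g$ is geodesically complete, and each point is joined to infinity by future- and past-directed timelike curves;
\item[(iii)] no Killing field of $g$ is timelike throughout a region $\{|x|>R\}$.
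\end{itemize}
\end{theorem}

Products with flat tori give geons on $\R^{1+3}\times\T^m$ for all $m\geq3$. Small data of finite energy for these compactifications therefore need not disperse. Stability theorems such as that of Huneau, Stingo \& Wyatt \cite{HSW} for $\R^{1+3}\times S^1$ assume smallness in weighted norms, in which our solutions are large.

The problem is formulated in Section \ref{KKformulation} and solved in Section \ref{KKapplication}. Perturbation from \eqref{Choquard} was used for the Einstein--Dirac system by Rota Nodari \cite{RN} and Stuart \cite{Stuart}.

\section{Proof of the main result}\label{proof}

Throughout this section $\kappa=n+2$. The symbols $\nabla$, $\Box$ and $\tr$ refer to $g_0$, while $D$ and $\dv$ refer to $g_H$.

\subsection{Formulation as an elliptic problem}

Define
$$G=\{A\in U(2):\det A=\pm1\}^q\times O(n-4q),$$
which acts linearly upon $x$. This action commutes with the action $\zeta_j\mapsto\ee^{\ii\vartheta_j}\zeta_j$ of $\T^q$, whose generators we call $J_1,\ldots,J_q$. Since $A^*\theta_j=(\det A)\theta_j$ for $A$ in the $j$th copy of $U(2)$, the tensor $\theta_j^2$ is $G$-invariant and $\Lie_{J_j}\theta_j^2=4\ii\theta_j^2$.

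\begin{lemma}\label{split}
Each $G$-invariant $1$-form or vector field is $\T^q$-invariant. Each real $G$-invariant symmetric $2$-tensor has the form
$$h=h_0+\sum_{j=1}^q\re(\varphi_j\theta_j^2),$$
where $h_0$ is $\T^q$-invariant and $\varphi_j$ is a complex function of $(t,r_1,\ldots,r_q,x')$, defined for $r_j\neq0$. The projections onto the summands are bounded in $\CC^k$ and preserve local regularity.
\end{lemma}

\begin{proof}
On the dense set where all $r_j$ are nonzero, the forms
$$\dd t,\quad\dd x',\quad\dd r_j,\quad\operatorname{Im}(\bar\zeta_j\cdot\dd\zeta_j),\quad\theta_j,\quad\bar\theta_j$$
are an $SU(2)^q$-invariant complex coframe. Because $SU(2)$ is transitive on $S^3$, the coefficients of an invariant tensor depend only upon $(t,r_1,\ldots,r_q,x')$. The element $\zeta_j\mapsto\ii\zeta_j$ of $G$ changes the signs of $\theta_j$, $\bar\theta_j$ and fixes the other forms. Each term therefore contains an even number of factors from $\{\theta_j,\bar\theta_j\}$ for every $j$, which gives the stated structure. The summands are Fourier components of $h$ with respect to $\T^q$, and are thus obtained by averaging over isometries.
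\end{proof}

The \emph{reverser} is the isometry $\mathcal R:(t,\zeta,x')\mapsto(-t,\bar\zeta,x')$. Let $\XX\subset\CC^3$ and $\ZZ\subset\CC^1$ consist of the real symmetric $2$-tensors along $\Sigma$ which are invariant under $G$ and $\mathcal R$. Invariance under $\mathcal R$ forces $\varphi_j$ to be real on $\Sigma$, so that
$$\XX=\XX_0\oplus\cdots\oplus\XX_q,\qquad h=h_0+\sum_{j=1}^qh_j,\qquad h_j=\psi_j\re\theta_j^2,$$
and similarly for $\ZZ$. Given $\omega\in\R^q$, we extend $h\in\XX$ to spacetime by
$$h^\omega=h_0+\sum_{j=1}^q\psi_j\re(\ee^{-\ii\omega_jt}\theta_j^2).$$
This is the unique extension which is invariant under the flow of
$$K=\partial_t+\tfrac14\sum_{j=1}^q\omega_jJ_j,$$
and it is also invariant under $G$ and $\mathcal R$. Set $g=g_0+h^\omega$, introduce DeTurck's vector field $W^\mu=g^{\alpha\beta}(\Gamma(g)-\Gamma(g_0))^\mu_{\alpha\beta}$ and define
$$\Phi(h,\omega)=\big(2\Ric(g)+2ng-\Lie_Wg\big)\big|_\Sigma.$$
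The tensor in parentheses is $K$-invariant, so it vanishes everywhere if $\Phi(h,\omega)=0$.

\begin{proposition}\label{analytic}
The map $\Phi$ is analytic from a neighbourhood of $(0,(\kappa,\ldots,\kappa))$ in $\XX\times\R^q$ into $\ZZ$, and $\Phi(0,\omega)=0$. It commutes with each of the involutions $h_j\mapsto-h_j$, $j\geq1$. If $\Phi(h,\omega)=0$ and $h$ is small then $g$ is smooth.
\end{proposition}

\begin{proof}
The tensor in parentheses is the sum of $-g^{\alpha\beta}\nabla_\alpha\nabla_\beta h^\omega$ and a polynomial in $g^{-1}$, $h^\omega$ and $\nabla h^\omega$ with parallel coefficients, and it vanishes for $h=0$. Along the totally geodesic slice $\Sigma$, tangential derivatives are given by $D$. The unit normal derivative is the sum of $V^{-1}\Lie_{\partial_t}$ and an algebraic term with coefficient $D\log V$, which is bounded together with its derivatives.

The crucial point is that $h\mapsto(\Lie_{\partial_t}^mh^\omega)|_\Sigma$ is bounded in $\CC^3$ and polynomial in $\omega$: it merely multiplies each complex Fourier component in Lemma \ref{split} by a constant. Hence $(h^\omega,\nabla h^\omega,\nabla^2h^\omega)|_\Sigma\in\CC^1$ depends polynomially upon $(h,\omega)$. Analyticity follows because $C^{1,1/2}$ is a Banach algebra and $V\geq1$.

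The construction commutes with the isometries of $g_0$. It follows that $\Phi$ takes values in $\ZZ$, and that it commutes with $\zeta_j\mapsto\ee^{\ii\pi/4}\zeta_j$, which acts upon $\XX$ and $\ZZ$ as the $j$th involution.

Finally, the equation $\Phi=0$ expresses $g^{ik}D_iD_kh$ (with spatial indices) as a smooth function of $x$, the Fourier components of $h$ and their first derivatives. Since $g^{ik}$ is positive definite, repeated use of Schauder's estimates shows that $h$, and hence $g$, is smooth.
\end{proof}

\subsection{The linear problem}

The standard formula for the linearised Ricci tensor gives
$$\dd_1\Phi[0,\omega]h=(Ph^\omega)|_\Sigma,\qquad Ph=-\Box h-2h+2(\tr h)g_0.$$
Let $P_0$ denote the action of $P$ upon time-independent tensors. For later use we record that the operator $\Delta_Vf=V^{-1}\dv(VDf)$, which is the action of $\Box$ upon time-independent functions, satisfies
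\begin{equation}\label{power}
-\Delta_VV^{-a}=\big(a(n-a)+a^2V^{-2}\big)V^{-a}.
\end{equation}
(Write $V=\cosh\rho$, so that $\Delta_V=\partial_\rho^2+((n-1)\coth\rho+\tanh\rho)\partial_\rho$ on radial functions.) We first treat the mean mode, using the barrier method of Graham \& Lee \cite{GL}.

\begin{lemma}\label{static}
For $k=0,1$ the operator $P_0$, and the operator $-\Box+n$ on time-independent vector fields, are isomorphisms $\CC^{k+2}\to\CC^k$. In particular $P_0:\XX_j\to\ZZ_j$ is an isomorphism for $j=0,\ldots,q$.
\end{lemma}

\begin{proof}
The substitution $\dd t=\ii\,\dd\tau$ transforms $g_0$ into the hyperbolic metric $V^2\dd\tau^2+g_H$ on $(\R/\mathbb Z)\times\R^n$. It identifies time-independent complex tensors with $\tau$-independent ones, preserves the norms and transforms $-\Box$ into the Riemannian operator $\nabla^*\nabla$. It thus suffices to treat $\nabla^*\nabla+c$, where $c=-2$ for trace-free tensors, $c=2n$ for pure traces and $c=n$ for vector fields.

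Let $w=V^{1-n}$. By \eqref{power} we have $(-\Delta_V+c)w\geq(n-3)w\geq w$. Suppose that $(\nabla^*\nabla+c)f=F$ in $\{|x|<R\}$ and $f=0$ on the boundary. At a point where $|f|/w$ attains a positive maximum $m$, Kato's inequality gives
$$mw\leq m(-\Delta_V+c)w\leq(\nabla^*\nabla+c)|f|\leq|F|.$$
Hence $\sup|f|/w\leq\sup|F|/w$, and the Dirichlet problem is uniquely solvable. Letting $R\to\infty$ and applying Schauder's estimates on unit balls, we obtain a global solution with $\|f\|_{k+2}\lesssim\|F\|_k$.

If $F=0$ and $f\in\CC^2$, then $V^2|f|$ tends to zero at infinity. It has no positive maximum, by the same argument with $w=V^{-2}$, because $2(n-2)+c>0$. The solution is therefore unique, and so inherits every symmetry of $F$.
\end{proof}

\begin{lemma}\label{tensor}
A function $\varphi(t,r_1,\ldots,r_q,x')$ satisfies
$$P(\varphi\theta_j^2)=-\big(\Box\varphi+4r_j^{-1}g_0(\nabla r_j,\nabla\varphi)+2\kappa\varphi\big)\theta_j^2\qquad\text{for }r_j\neq0.$$
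\end{lemma}

\begin{proof}
We omit the index $j$ and use a dot for the bilinear extension of $g_0$. The functions $u$, $v$ are restrictions of null, mutually orthogonal linear functions on $\R^{2,n}$ to the quadric which represents anti-de Sitter space. Therefore
$$\nabla\dd u=ug_0,\quad\nabla\dd v=vg_0,\quad\nabla u\cdot\nabla u=u^2,\quad\nabla u\cdot\nabla v=uv,\quad\nabla v\cdot\nabla v=v^2.$$
It follows that $\nabla_Y\theta=Y(u)\,\dd v-Y(v)\,\dd u$ for every vector $Y$, and that
$$\theta\cdot\theta=0,\qquad\Box\theta=n\theta,\qquad\nabla^\alpha\theta\otimes\nabla_\alpha\theta=\theta^2.$$
The $\zeta$-component of $\nabla\varphi$ is $\lambda\zeta$ with $\lambda=r^{-1}\nabla r\cdot\nabla\varphi$, so that $\nabla_{\nabla\varphi}\theta=\lambda\theta$. Thus $\varphi\theta^2$ is trace-free and
$$\Box(\varphi\theta^2)=\big(\Box\varphi+4\lambda+(2n+2)\varphi\big)\theta^2.\qedhere$$
\end{proof}

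The linearisation $\dd_1\Phi[0,\omega]$ is consequently diagonal. It equals $P_0$ on $\XX_0$, and on $\XX_j$, $j\geq1$, it equals $L_j(\omega_j)=P_0-\omega_j^2V^{-2}$, where
\begin{equation}\label{Lj}
L_j(\omega_j)(\psi\re\theta_j^2)=-\Big(\frac{\dv(Vr_j^4D\psi)}{Vr_j^4}+2\kappa\psi+\frac{\omega_j^2}{V^2}\psi\Big)\re\theta_j^2.
\end{equation}
Note that $|\re\theta_j^2|^2=2r_j^4$. Define
$$e_j=V^{-\kappa}\re\theta_j^2,\qquad\ell_j(F)=\int_\Sigma\langle F_j,e_j\rangle V\,\dd\mathrm{vol}_{g_H}.$$
The tensor $e_j$ and its derivatives are $O(V^{-n})$, so that $e_j\in\XX_j$ and $\ell_j$ is bounded on $\ZZ$.

\begin{proposition}\label{kernel}
The operator $L_j(\kappa):\XX_j\to\ZZ_j$ has kernel $\R e_j$ and range $\ZZ_j\cap\ker\ell_j$. Furthermore $L_j(\omega_j)e_j=(\kappa^2-\omega_j^2)V^{-2}e_j$.
\end{proposition}

\begin{proof}
Since $g_H(Dr_j,DV)=r_jV$, equation \eqref{power} with $a=\kappa$ yields
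$$\frac{\dv(Vr_j^4DV^{-\kappa})}{Vr_j^4}=(2\kappa-\kappa^2V^{-2}-4\kappa)V^{-\kappa},$$
and the last assertion follows from \eqref{Lj}.

Suppose that $h=fe_j\in\XX_j$ lies in the kernel. Then $\dv(\varpi Df)=0$ in $\{r_j\neq0\}$, where $\varpi=V^{1-2\kappa}r_j^4$, so that
$$\int\chi^2\varpi|Df|^2\leq4\int\varpi f^2|D\chi|^2=2\int V|h|^2|D\chi|^2$$
for each cut-off function $\chi$ with compact support in that set. Cutting off at distance $\delta$ from $\{r_j=0\}$, which has codimension four, contributes $O(\delta^2)$ to the right-hand side. Cutting off in $R<\rho<R+1$ contributes $O(\ee^{(n-2(n-1))R})$. Letting $\delta\to0$ and then $R\to\infty$, we find that $f$ is constant.

Multiplication by $V^{-2}$ is compact $\XX_j\to\ZZ_j$, so $L_j(\kappa)$ is Fredholm with index zero by Lemma \ref{static}. It is formally symmetric with respect to the measure $V\dd\mathrm{vol}_{g_H}$, and the boundary terms on $\{\rho=R\}$ in Green's formula for $h\in\XX_j$ and $e_j$ are $O(\ee^{(1-n)R})$. Its range is therefore contained in $\ker\ell_j$, and equality holds because the range has codimension one.
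\end{proof}

\subsection{Reduction}

We now have a $q$-fold semisimple resonance and $q$ detuning parameters $\omega_j-\kappa$. Set $c_j=\ell_j(V^{-2}e_j)>0$, let $\Pi F=\sum_jc_j^{-1}\ell_j(F)V^{-2}e_j$ and write
$$h=\sum_{j=1}^qs_je_j+w,\qquad w\in\XX':=\{w\in\XX:\Pi(V^{-2}w)=0\}.$$
By Lemma \ref{static} and Proposition \ref{kernel}, the operator $\dd_1\Phi[0,(\kappa,\ldots,\kappa)]$ is an isomorphism $\XX'\to\ker\Pi$. The implicit-function theorem shows that $(I-\Pi)\Phi=0$ has a locally unique, analytic solution $w=w(s,\omega)$. Because $(I-\Pi)L_j(\omega_j)e_j=0$, it satisfies $w=O(|s|^2)$. The equation $\Phi=0$ is thus reduced to
$$f_j(s,\omega):=\ell_j\Big(\Phi\Big(\sum_{i=1}^qs_ie_i+w(s,\omega),\omega\Big)\Big)=0,\qquad j=1,\ldots,q.$$

\begin{lemma}\label{reduced}
There is an analytic function $\omega(s)$ with $\omega_j(s)=\kappa+O(|s|^2)$ such that $f_j(s,\omega(s))=0$ for all $j$ and all small $s$.
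\end{lemma}

\begin{proof}
The reduction respects the involutions in Proposition \ref{analytic}, by the uniqueness of $w$. Hence $f_j$ is odd in $s_j$ and even in the other amplitudes, so that
$$f_j(s,\omega)=s_j\tilde f_j(s_1^2,\ldots,s_q^2,\omega)$$
with $\tilde f_j$ analytic. Proposition \ref{kernel} gives $\tilde f_j(0,\omega)=c_j(\kappa^2-\omega_j^2)$. The Jacobian matrix of $\tilde f$ with respect to $\omega$ at the resonance is $-2\kappa\operatorname{diag}(c_1,\ldots,c_q)$, and we solve $\tilde f=0$ for $\omega$ by the implicit-function theorem.
\end{proof}

We have obtained smooth metrics $g=g_s$ of the form \eqref{form} which satisfy Theorem \ref{main}(i) and $2\Ric(g)+2ng=\Lie_Wg$. Observe that $h_j\neq0$ if $s_j\neq0$, since $\ell_j(V^{-2}h)=c_js_j$.

\subsection{Verification of the geometric properties}

The next three results complete the proof of Theorem \ref{main}.

\begin{proposition}
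The vector field $W$ vanishes for small $s$, so that $g_s$ solves \eqref{Einstein}.
\end{proposition}

\begin{proof}
The field $W$ is $G$-invariant, and hence $\T^q$-invariant by Lemma \ref{split}. Since it is also $K$-invariant it is independent of time, and $W|_\Sigma\in\CC^2$. The contracted Bianchi identity gives
$$\Box_gW+\Ric(g)W=0.$$
Regarded as a map $\CC^2\to\CC^0$ on time-independent fields, the operator on the left differs from $\Box-n$ by $O(|s|)$ in norm. It is therefore injective by Lemma \ref{static}.
\end{proof}

\begin{proposition}
Assertion (ii) of Theorem \ref{main} holds for small $s$.
\end{proposition}

\begin{proof}
The metric $V^{-2}g_0$ is the product of $-\dd t^2$ and a round hemisphere, whose boundary has defining function $V^{-1}$. In smooth coordinates on this product, the derivatives of $V^{-2}h^\omega$ of order $k\leq2$ are $O(|s|V^{k+1-n})$ and thus vanish at the boundary. This gives the $C^2$ extension. Curves which move through the hemisphere with speed $\frac12$ remain timelike, and they join each point to the boundary.

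Let $\dot\sigma$ be the velocity of a geodesic. Its products with $K$ and with the generators of $SU(2)^q$ are conserved. At each point $J_j$ is a linear combination, with bounded coefficients, of the generators of the $j$th copy of $SU(2)$, because their values form an orthogonal frame for the sphere $|\zeta_j|=r_j$ and have the same Euclidean length as $J_j$. Hence
$$E=g(\dot\sigma,\partial_t)=g(\dot\sigma,K)-\tfrac14\sum_j\omega_jg(\dot\sigma,J_j)$$
is bounded. Since $g-g_0$ is uniformly small with respect to the complete Riemannian metric $V^2\dd t^2+g_H$, the length of $\dot\sigma$ in that metric satisfies
$$|\dot\sigma|^2\lesssim|g(\dot\sigma,\dot\sigma)|+V^{-2}E^2.$$
It is therefore bounded, and the geodesic is complete.
\end{proof}

\begin{proposition}
Assertion (iii) of Theorem \ref{main} holds for small $s\neq0$.
\end{proposition}

\begin{proof}
Suppose that the Killing field $\xi$ is timelike in the connected region $\{|x|>R\}$. The future cones are convex and $G$ preserves the time orientation, so after averaging we may assume that $\xi$ is $G$-invariant. It then commutes with $\T^q$ by Lemma \ref{split}, and Killing's equation splits into its Fourier components
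\begin{equation}\label{Killing}
\Lie_\xi(g_0+h_0)=0,\qquad\Lie_\xi(\psi_j\ee^{-\ii\omega_jt}\theta_j^2)=0.
\end{equation}

A $G$-invariant Killing field of $g_0+h_0$ is determined by a $G$-invariant vector and a $G$-invariant $2$-form at the origin. The only such vectors are the multiples of $\partial_t$, and the only such $2$-forms are the combinations of the K\"ahler forms of the $q$ factors $\C^2$. These Killing fields thus form a space of dimension at most $q+1$. It contains $\partial_t,J_1,\ldots,J_q$, so that $\xi=a\partial_t+\sum_jb_jJ_j$ with constant coefficients.

Choose $j$ with $s_j\neq0$. The second equation in \eqref{Killing} gives $4b_j=a\omega_j$. At points where $\zeta_j$ is the only nonzero component of $x$ we therefore have
$$g(\xi,\xi)=a^2\big(-1-r_j^2+\tfrac1{16}\omega_j^2r_j^2+O(V^{3-n})\big).$$
This quantity is nonnegative for large $r_j$ because $\omega_j$ is close to $n+2\geq6$, which is a contradiction.
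\end{proof}

\section{Kaluza--Klein geons}\label{KKformulation}

We turn to Theorem \ref{KK}; from here on $g$, $h$ and $W$ have new meanings. The metric \eqref{KKform} has the form $g_5+M_{ab}\,\dd y_a\dd y_b$, where $g_5=-N^2\dd t^2+\gamma$ and $\det M=1$. Such a metric is Ricci flat if and only if
$$\Ric(g_5)=\tfrac14\tr\big(M^{-1}\dd M\,M^{-1}\dd M\big)$$
and $M$ is a wave map into the hyperbolic plane $SL(2,\R)/SO(2)$ (see Maison \cite{Maison}). In our case $M$ has geodesic polar coordinates $(\eta,\omega t)$, and these equations are
$$\Ric(g_5)=\tfrac12(\dd\eta^2+\omega^2\sinh^2\eta\,\dd t^2),\qquad\Box_{g_5}\eta+\omega^2N^{-2}\sinh\eta\cosh\eta=0.$$
(The angular component of the wave-map equation holds automatically, since $g_5$ is static and $\eta$ is independent of $t$.) Once again no higher harmonics in time appear. In terms of the Riemannian metric $\hat g=N^2\dd\tau^2+\gamma$ the equations become
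\begin{equation}\label{true}
2\Ric(\hat g)=\dd\eta^2-\omega^2\sinh^2\eta\,\dd\tau^2,\qquad\Delta_{\hat g}\eta+\omega^2\hat g^{\tau\tau}\sinh\eta\cosh\eta=0.
\end{equation}

Write $\hat g_{\mu\nu}=\delta_{\mu\nu}+h_{\mu\nu}$ in the coordinates $(\tau,x,z)$ and set $W^\mu=\hat g^{\alpha\beta}\Gamma(\hat g)^\mu_{\alpha\beta}$. Replacing $2\Ric(\hat g)$ by $2\Ric(\hat g)-\Lie_W\hat g$ and $\Delta_{\hat g}\eta$ by $\Delta_{\hat g}\eta+W\eta$, we arrive at the elliptic system
\begin{align}
-\hat g^{\alpha\beta}\partial_\alpha\partial_\beta h+\mathcal Q(h)(\partial h,\partial h)&=\dd\eta^2-\omega^2\sinh^2\eta\,\dd\tau^2,\label{red1}\\
\hat g^{\alpha\beta}\partial_\alpha\partial_\beta\eta+\omega^2\hat g^{\tau\tau}\sinh\eta\cosh\eta&=0,\label{red2}
\end{align}
where $\mathcal Q(h)$ is a quadratic form which depends analytically upon $h$. We seek $\tau$-independent solutions which are invariant under $\tau\mapsto-\tau$, $z\mapsto-z$ and the action of $O(3)$ upon $x$, and satisfy
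$$h(x,z+\pi)=h(x,z),\qquad\eta(x,z+\pi)=-\eta(x,z).$$
The system respects these conditions. The last of them excludes the $z$-independent part of $\eta$, which would radiate.

The gauge condition is recovered by the maximum-principle argument of Figueras, Lucietti \& Wiseman \cite{FLW}.

\begin{proposition}\label{KKgauge}
A smooth solution of \eqref{red1}, \eqref{red2} in this class with $h,\partial h\to0$ as $|x|\to\infty$ satisfies $W=0$, and hence solves \eqref{true}.
\end{proposition}

\begin{proof}
All operations in this proof refer to $\hat g$. Apply $\dv-\frac12\dd\tr$ to \eqref{red1}. The right-hand side yields
$$(\Delta\eta+\omega^2\hat g^{\tau\tau}\sinh\eta\cosh\eta)\,\dd\eta=-(W\eta)\,\dd\eta$$
by \eqref{red2}, so that $\Delta W+\Ric(W)=(W\eta)\nabla\eta$. Since $W^\tau=0$, equation \eqref{red1} also gives $2\Ric(W,W)=W(|W|^2)+(W\eta)^2$. Therefore
$$\Delta|W|^2+W(|W|^2)=2|\nabla W|^2+(W\eta)^2\geq0.$$
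The function $|W|^2$ is independent of $\tau$ and tends to zero at infinity, so it vanishes by the maximum principle.
\end{proof}

\section{Bifurcation from the continuous spectrum}\label{KKapplication}

We detune the frequency by writing $\omega^2=1-\eps^2$, introduce $X=\eps x$ and set
\begin{equation}\label{ansatz}
\eta=\eps^2\big(A(X)\cos z+\eps B(X,z)\big),\qquad h=\eps^2\big(U(X)+\eps k(X,z)\big).
\end{equation}
Here $A$ is the common amplitude of the two resonant modes and $U$ is the mean mode, while $B$ and $k$ contain only Fourier modes $\ee^{\ii mz}$ with $|m|\geq2$. In this section $\nabla$ and $\Delta$ refer to $X$, and $\partial=(\eps\nabla,\partial_z)$.

\subsection{Function spaces}

With $\langle X\rangle=(1+|X|^2)^{1/2}$, define
\begin{align*}
Y&=\{f:\langle X\rangle f\in H^3(\R^3\times S^1)\},&Y_\eps&=\{f:f,\partial f,\partial^2f\in Y\},\\
Y_2&=\{f:\langle X\rangle f\in H^5(\R^3)\},&Z&=(-\Delta)^{-1}Y_0,
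\end{align*}
where $Y_0$ is the $z$-independent subspace of $Y$ and $\|U\|_Z=\|\Delta U\|_Y$. We take $A\in Y_2$, $U\in Z$ and $B,k\in Y_\eps$, subject to the symmetries in Section \ref{KKformulation}. By Moser's product estimate the space
$$\mathcal M=\{a\in L^\infty:\nabla a,\partial_za\in H^2(\R^3\times S^1)\}$$
is a Banach algebra which contains $Y$ and acts boundedly upon $H^3$ and $Y$.

\begin{lemma}\label{spaces}
\hspace{1cm}
\begin{itemize}
\item[(i)] For $U\in Z$ one has $\nabla^2U\in Y$, $\nabla U\in H^4$ and $U,\langle X\rangle\nabla U\in\mathcal M$, with norms bounded by a multiple of $\|U\|_Z$. Both $U$ and $\nabla U$ tend to zero at infinity.
\item[(ii)] The operator $1-\Delta:Y_2\to Y_0$ is an isomorphism.
\item[(iii)] On functions containing only modes $|m|\geq2$, the operator $-\partial_z^2-\eps^2\Delta-c:Y_\eps\to Y$ has an inverse which is bounded uniformly for $0<\eps\leq1$ and $0\leq c\leq1$.
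\end{itemize}
\end{lemma}

\begin{proof}
Let $F=-\Delta U$. Its Fourier transform satisfies $\langle\xi\rangle^3\hat F,\langle\xi\rangle^3\nabla\hat F\in L^2(\R^3)$, and hence $\langle\xi\rangle^3|\xi|^{-1}\hat F\in L^2$ by Hardy's inequality. This gives $\nabla U\in H^4$ and $\nabla^2U\in Y$. The transforms of $U$ and $X_i\nabla U$ are bounded by a multiple of $|\xi|^{-2}|\hat F|+|\xi|^{-1}|\nabla\hat F|$, which is integrable by the Cauchy--Schwarz inequality. Part (i) follows.

A Fourier multiplier is bounded on $Y$ if its symbol and the first $\xi$-derivatives of its symbol are bounded. This criterion applies to $p(\xi)/(1+|\xi|^2)$ and, uniformly, to $p(\eps\xi,m)/(m^2+\eps^2|\xi|^2-c)$ for each monomial $p$ of degree at most two, which proves (ii) and (iii).
\end{proof}

\subsection{The reduced equations}

We project \eqref{red2} onto $\cos z$ and \eqref{red1} onto the mean mode, dividing both by $\eps^4$, and divide the complementary projections by $\eps^3$.

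\begin{proposition}
Equations \eqref{red1}, \eqref{red2} are equivalent to
\begin{align}
-\Delta A+A-(U_{zz}-U_{\tau\tau})A&=\eps R_1,\label{a}\\
-\Delta U-\tfrac12A^2(\dd z^2-\dd\tau^2)&=\eps R_2,\label{b}\\
-(\partial_z^2+\eps^2\Delta+\omega^2)B&=\eps R_3,\label{c}\\
-(\partial_z^2+\eps^2\Delta)k&=\eps R_4,\label{d}
\end{align}
where subscripts on $U$ denote tensor components. On each bounded subset of $Y_2\times Z\times Y_\eps\times Y_\eps$ the remainders are bounded and Lipschitz maps into $Y$, uniformly for small $\eps$.
\end{proposition}

\begin{proof}
We write $O(\eps^m)$ for $\eps^m$ times a map with the stated property. By \eqref{ansatz},
$$\partial h=\eps^3(\partial_xU/\eps+\partial k)=\eps^3(\nabla U+\partial k),\qquad\partial^2h=\eps^4\nabla^2U+\eps^3\partial^2k,$$
while $h$, $\hat g^{-1}-I$ and $\eta$ are of size $\eps^2$ in $\mathcal M$. Lemma \ref{spaces}(i) shows that products of two components of $\nabla U$ lie in $Y$. Therefore
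$$(\hat g^{\alpha\beta}-\delta^{\alpha\beta})\partial_\alpha\partial_\beta h=O(\eps^5),\qquad\mathcal Q(h)(\partial h,\partial h)=O(\eps^6),$$
and the right-hand side of \eqref{red1} is
$$\eps^4A^2(\sin^2z\,\dd z^2-\cos^2z\,\dd\tau^2)+O(\eps^5).$$
These formulae give \eqref{b} and \eqref{d}.

The linear part of \eqref{red2} is
$$\eps^4(\Delta A-A)\cos z+\eps^3(\partial_z^2+\eps^2\Delta+\omega^2)B.$$
All second derivatives of $\eta$ are $O(\eps^3)$, except for $\partial_z^2\eta=-\eps^2A\cos z+O(\eps^3)$. The nonlinear part of \eqref{red2} is thus
$$-h_{zz}\partial_z^2\eta-h_{\tau\tau}\eta+O(\eps^5)=\eps^4(U_{zz}-U_{\tau\tau})A\cos z+O(\eps^5),$$
which gives \eqref{a} and \eqref{c}.
\end{proof}

We use two known facts about \eqref{Choquard}. It has a positive radial ground state $Q$, which is smooth and decays exponentially together with its derivatives (Lieb \cite{Lieb}). The kernel in $L^2(\R^3)$ of
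$$L_+A=-\Delta A+A-\Psi A-2Q(-\Delta)^{-1}(QA)$$
is spanned by the three first derivatives of $Q$ (Lenzmann \cite{Lenzmann}), and so contains no nonzero radial function.

\begin{lemma}
For small $\eps$, equations \eqref{a}--\eqref{d} have a solution at distance $O(\eps)$ from
$$(A,U,B,k)=\big(Q,\tfrac12\Psi(\dd z^2-\dd\tau^2),0,0\big).$$
\end{lemma}

\begin{proof}
The left-hand sides vanish at this point. Those of \eqref{c}, \eqref{d} are uniformly invertible linear operators by Lemma \ref{spaces}(iii). Those of \eqref{a}, \eqref{b} are quadratic and independent of $\eps$, $B$ and $k$, with linearisation
$$(A,U)\mapsto\big(-\Delta A+A-\Psi A-Q(U_{zz}-U_{\tau\tau}),\ -\Delta U-QA(\dd z^2-\dd\tau^2)\big).$$
Because $Q$ and $\Psi$ decay, this operator is a compact perturbation of the isomorphism $(1-\Delta,-\Delta):Y_2\times Z\to Y_0\times Y_0$. An element of its kernel satisfies $U=(-\Delta)^{-1}(QA)(\dd z^2-\dd\tau^2)$, and hence $L_+A=0$. Since $A$ is radial, the kernel is trivial.

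The linearisation of the left-hand sides of all four equations thus has a uniformly bounded inverse. The contraction-mapping principle now applies in a ball of radius $C\eps$ about the given point, for a sufficiently large constant $C$.
\end{proof}

\subsection{Verification of the geometric properties}

For fixed $\eps$ the solution lies in $H^5_{\mathrm{loc}}\subset C^{2,1/2}_{\mathrm{loc}}$. It is real-analytic by elliptic regularity, and Proposition \ref{KKgauge} shows that \eqref{KKform} is Ricci flat. It remains to check the three assertions of Theorem \ref{KK}.

\begin{proof}[Proof of (i)]
The formula for $\eta$ and the $L^2$ estimate follow from \eqref{ansatz}, since the change of variable $X=\eps x$ contributes a factor $\eps^{-3/2}$ to $L^2$ norms. The functions $A$, $B$ and $k$ are $O(\langle X\rangle^{-1})$ by Sobolev's embedding theorem.

The function $F=-\Delta U$ is the $z$-average of the nonlinear terms in \eqref{red1}, divided by $\eps^4$. It is therefore bounded by the average of a sum of terms $|f_1f_2|$, $|Uf_1|$ and $|\nabla U|^2$, with $f_1$, $f_2$ bounded in $Y$. Since $\langle X\rangle^{-1}U\in L^2$ by Hardy's inequality, $F$ is bounded in $L^1$. Moreover $|F|$ is radial, so Newton's theorem gives $|U|\leq\|F\|_{L^1}/(4\pi|X|)$.
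\end{proof}

\begin{proof}[Proof of (ii)]
The light cones are uniformly close to those of $g_\flat$, so that straight lines with speed $\frac12$ are timelike. Lift a geodesic $\sigma$ with affine parameter $\lambda$ to the cover on which $y\in\R^2$. The momenta $g(\dot\sigma,\partial_{y_a})$ are conserved, so that $\dot y$ is bounded and $|y|\lesssim1+|\lambda|$. On this cover
$$\partial_t+\tfrac12\omega(y_1\partial_{y_2}-y_2\partial_{y_1})$$
is also a Killing field, whence $|g(\dot\sigma,\partial_t)|\lesssim1+|\lambda|$. Since $g(\dot\sigma,\dot\sigma)$ is constant, every component of $\dot\sigma$ is $O(1+|\lambda|)$ and the geodesic is complete.
\end{proof}

\begin{proof}[Proof of (iii)]
Suppose that a Killing field $\xi$ is timelike in $\{|x|>R\}$. After averaging over $\T^2$ we may assume that it commutes with $\partial_{y_1}$ and $\partial_{y_2}$. It then annihilates the functions $g(\partial_{y_a},\partial_{y_b})$, and hence $\cosh\eta$ and $\ee^{-\ii\omega t}\sinh\eta$. It follows that $\dd t(\xi)=0$ wherever $\eta\neq0$. This set is dense, because $\eta$ is analytic and not identically zero. But $\dd t$ is timelike, so $\xi$ cannot be timelike at such a point.
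\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGN} R. Ahmad, M. D. Groves \& D. Nilsson, A resonant Lyapunov centre theorem with an application to doubly periodic travelling hydroelastic waves, arXiv:2307.07194.
\bibitem{AS} S. Alexakis \& V. Schlue, Non-existence of time-periodic vacuum space-times, \emph{J. Differential Geom.} \textbf{108} (2018), 1--62.
\bibitem{ACD} M. T. Anderson, P. T. Chru\'sciel \& E. Delay, Non-trivial, static, geodesically complete, vacuum space-times with a negative cosmological constant, \emph{J. High Energy Phys.} \textbf{10} (2002), 063.
\bibitem{BCS} P. Bizo\'n, T. Chmaj \& B. G. Schmidt, Critical behavior in vacuum gravitational collapse in $4+1$ dimensions, \emph{Phys. Rev. Lett.} \textbf{95} (2005), 071102.
\bibitem{BR} P. Bizo\'n \& A. Rostworowski, Weakly turbulent instability of anti-de Sitter spacetime, \emph{Phys. Rev. Lett.} \textbf{107} (2011), 031102.
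\bibitem{BW} P. Bizo\'n \& A. Wasserman, On existence of mini-boson stars, \emph{Commun. Math. Phys.} \textbf{215} (2000), 357--373.
\bibitem{BH} D. R. Brill \& J. B. Hartle, Method of the self-consistent field in general relativity and its application to the gravitational geon, \emph{Phys. Rev.} \textbf{135} (1964), B271--B278.
\bibitem{CS} A. Chatzikaleas \& J. Smulevici, Nonlinear periodic waves on the Einstein cylinder, \emph{Anal. PDE} \textbf{17} (2024).
\bibitem{CDK} P. T. Chru\'sciel, E. Delay \& P. Klinger, Non-singular spacetimes with a negative cosmological constant: V. Boson stars, \emph{Lett. Math. Phys.} \textbf{108} (2018).
\bibitem{DHS} \'O. J. C. Dias, G. T. Horowitz \& J. E. Santos, Gravitational turbulent instability of anti-de Sitter space, \emph{Class. Quantum Grav.} \textbf{29} (2012), 194002.
\bibitem{DIMSW} \'O. J. C. Dias, T. Ishii, K. Murata, J. E. Santos \& B. Way, Gregory--Laflamme and superradiance encounter black resonator strings, \emph{J. High Energy Phys.} (2023).
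\bibitem{FLW} P. Figueras, J. Lucietti \& T. Wiseman, Ricci solitons, Ricci flow and strongly coupled CFT in the Schwarzschild Unruh or Boulware vacua, \emph{Class. Quantum Grav.} \textbf{28} (2011), 215018.
\bibitem{GL} C. R. Graham \& J. M. Lee, Einstein metrics with prescribed conformal infinity on the ball, \emph{Adv. Math.} \textbf{87} (1991), 186--225.
\bibitem{HS} G. T. Horowitz \& J. E. Santos, Geons and the instability of anti-de Sitter spacetime, \emph{Surv. Differ. Geom.} \textbf{20} (2015), 321--335.
\bibitem{HSW} C. Huneau, A. Stingo \& Z. Wyatt, The global stability of the Kaluza--Klein spacetime, arXiv:2307.15267.
\bibitem{IM} T. Ishii \& K. Murata, Black resonators and geons in AdS$_5$, \emph{Class. Quantum Grav.} \textbf{36} (2019), 125011.
\bibitem{Lenzmann} E. Lenzmann, Uniqueness of ground states for pseudorelativistic Hartree equations, \emph{Anal. PDE} \textbf{2} (2009), 1--27.
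\bibitem{Lieb} E. H. Lieb, Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation, \emph{Stud. Appl. Math.} \textbf{57} (1977), 93--105.
\bibitem{Maison} D. Maison, Ehlers--Harrison-type transformations for Jordan's extended theory of gravitation, \emph{Gen. Relativity Gravitation} \textbf{10} (1979), 717--723.
\bibitem{MR} M. Maliborski \& A. Rostworowski, Time-periodic solutions in an Einstein AdS--massless-scalar-field system, \emph{Phys. Rev. Lett.} \textbf{111} (2013), 051102.
\bibitem{Mos} G. Moschidis, A proof of the instability of AdS for the Einstein--massless Vlasov system, \emph{Invent. Math.} \textbf{231} (2023), 467--672.
\bibitem{RN} S. Rota Nodari, Perturbation method for particle-like solutions of the Einstein--Dirac equations, \emph{Ann. Henri Poincar\'e} \textbf{10} (2010), 1377--1393.
\bibitem{Stuart} D. Stuart, Existence and Newtonian limit of nonlinear bound states in the Einstein--Dirac system, \emph{J. Math. Phys.} \textbf{51} (2010), 032501.
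\bibitem{Wheeler} J. A. Wheeler, Geons, \emph{Phys. Rev.} \textbf{97} (1955), 511--536.
\end{thebibliography}

\end{document}
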